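\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pp}{\partial_{\parallel}}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\js}{\langle s\rangle}
\newcommand{\y}{{\bf y}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{On the Landau Limit of the Balescu-Lenard Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Balescu-Lenard, Landau equation, Coulomb logarithm, Penrose stability}

\begin{abstract}
Landau's collision operator is traditionally obtained from the Balescu-Lenard operator by sending the Coulomb logarithm to infinity. We justify this approximation for the nonlinear, spatially homogeneous equation with Coulomb interaction, for data of any size with Maxwellian tails. It holds with an optimal rate as long as the Landau solution is Penrose stable, and it cannot hold once that solution has a growing mode. If the Landau solution is stable forever and the tails have the equilibrium temperature and density, then the Balescu-Lenard solution is global and the error bound is uniform in time.
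\end{abstract}
\maketitle
\tableofcontents

\section{Introduction to the Landau Limit}

The collisional relaxation of a spatially homogeneous Coulomb plasma is governed by the equation of Balescu \cite{B} and Lenard \cite{L}:
\begin{equation}\label{BL}
\frac{\partial F}{\partial t}=\frac1{\log k_0}\nabla\cdot\int_{\R^3}{\bf B}(v,v-v_*,\nabla F)\left\{F_*\nabla F-(\nabla F)_*F\right\}dv_*.
\end{equation}
Here $F=F(t,v)$ with $v\in\R^3$, and $F_*=F(t,v_*)$. The kernel and the dielectric function are
$$
{\bf B}=\int_{|k|\le k_0}\frac{k\otimes k}{|k|^4}\frac{\delta(k\cdot[v-v_*])}{|\epsilon|^2}\,dk,
\qquad
\epsilon=1+\frac{\Psi(\hat k,\hat k\cdot v)}{|k|^2},
$$
where $\hat k=k/|k|$ and
\begin{equation}\label{Psi}
\Psi(\omega,z)=\int_{\R^3}\frac{\omega\cdot\nabla F(v)}{z-\omega\cdot v}\,dv,\qquad \omega\in S^2,\quad \im z<0 .
\end{equation}
For real $z$ we take the boundary value. The physical constants are set to one, $k_0$ is the usual cut-off at large wavenumbers, and time has been rescaled by the Coulomb logarithm $\log k_0$.

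Since $\epsilon$ is close to one for large $|k|$, Lenard argued that \eqref{BL} reduces as $k_0\to\infty$ to the Landau equation
\begin{equation}\label{Landau}
\frac{\partial F}{\partial t}=\nabla\cdot\int_{\R^3}{\bf b}(v-v_*)\left\{F_*\nabla F-(\nabla F)_*F\right\}dv_*,
\quad
{\bf b}(z)=\frac{\pi}{|z|}\Big(I-\frac{z\otimes z}{|z|^2}\Big).
\end{equation}
This is the standard explanation of why \eqref{Landau} describes a plasma, and of how shielding removes the infrared divergence in Landau's derivation. The purpose of this paper is to decide when the reduction is valid for solutions.

The passage from the Boltzmann equation to \eqref{Landau} is well understood \cite{AV}. Much less is known about \eqref{BL}. Its linearization was studied by Merchant and Liboff \cite{ML} and by Strain \cite{S}. Duerinckx and Winter \cite{DW} built a nonlinear theory for smooth potentials, which Jung and Nguyen \cite{JN} recently extended to a periodic box; see \cite{CGMT} for numerical work. The result closest to ours is \cite[Theorem 4]{DW}. It gives weak convergence to the Landau equation for smooth potentials of shrinking range and for small perturbations of a Maxwellian. In that regime $\epsilon$ tends to one uniformly. For the Coulomb potential even local existence is left open in \cite{DW}, and we know of no published proof of the Landau limit, or of global existence for large data.

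There are two obstacles. First, Strain \cite[Theorem 6]{S} discovered that at the Maxwellian
$$
\mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}
$$
the kernel ${\bf B}$ grows almost like $e^{|v|^2/2}$ in some directions. Thus ${\bf B}/\log k_0-{\bf b}$ is far from uniformly small. Second, ${\bf B}$ is singular wherever $\epsilon$ vanishes. This can be caused by an arbitrarily small bump far out in the tail of $F$. For these reasons we measure $F$ relative to $\mu$ itself, and write
$$
F=\mu u=\mu(1+g).
$$
Let $\Omega$ stand for the rotation fields $v_a\partial_b-v_b\partial_a$, and let $\nabla^i\Omega^lg$ be the array of all derivatives of that type. With $\jv=(1+|v|^2)^{1/2}$ we define
$$
\|g\|_N^2=\sum_{i+l\le N}\int_{\R^3}w^2|\nabla^i\Omega^lg|^2dv,\qquad w=\jv^{-3/4}.
$$
The corresponding space is $X^N$, and $X^\infty=\bigcap_NX^N$ contains the Schwartz class $\mathcal S$. We also write $|g|_\mu^2=\int\mu g^2dv$.

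We call $F$, or $g$, \emph{admissible} if $F>0$ and $g\in X^\infty$. No smallness is required. We call it \emph{normalized} if it has the mass, momentum and energy of $\mu$. Following Penrose \cite{P}, $F$ is \emph{stable} if
$$
\Psi(\omega,s)\notin(-\infty,0]\qquad\text{for all }(\omega,s)\in S^2\times\R .
$$
It \emph{has a growing mode} if $\Psi(\omega,z)\in(-\infty,0)$ for some $\omega$ and some $z$ with $\im z<0$. A \emph{smooth solution} is a positive solution with $g\in C^1_tX^N$ for every $N$.

Using the theorem of Guillen and Silvestre \cite{GS}, we check in Lemma \ref{lem:landau} that each admissible $F_0$ generates a global smooth solution $F_L=\mu(1+g_L)$ of \eqref{Landau}. Our first result concerns bounded time intervals.

\begin{theorem}\label{thm:finite}
Let $F_0$ be admissible, and suppose that $F_L(t)$ is stable for $0\le t\le T$. Then for all sufficiently large $k_0$, equation \eqref{BL} has a unique smooth solution on $[0,T]$ with initial datum $F_0$. This solution is stable, and for every $N$
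$$
\sup_{0\le t\le T}\|g(t)-g_L(t)\|_N\le\frac{C_N}{\log k_0}.
$$
\end{theorem}

The rate cannot be improved (Remark \ref{thm:finite}.1). Our main result removes the restriction on time.

\begin{theorem}\label{thm:global}
Let $F_0$ be admissible and normalized, and suppose that $F_L(t)$ is stable for all $t\ge0$. Then for all sufficiently large $k_0$ the solution of \eqref{BL} is global, smooth and stable. There are $C,c>0$, independent of $k_0$, such that for all $t\ge0$
\begin{gather*}
\int_{\R^3}\frac{|F(t)-F_L(t)|^2}{\mu}\,dv\le\frac{C}{(\log k_0)^2},
\\
|g(t)|_\mu\le Ce^{-ct^{2/3}},\qquad \|g(t)\|_{L^\infty}\le C(1+t)^{-1/24}.
\end{gather*}
\end{theorem}

\noindent{\bf Corollary \ref{thm:global}.1}. {\it Among admissible normalized data, those to which Theorem \ref{thm:global} applies form an open set for $\|\cdot\|_{12}$. This set contains all isotropic data. Every Landau solution with an admissible normalized datum enters it in finite time.}
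\medskip

In particular we obtain global solutions of \eqref{BL} which have no symmetry and start far from equilibrium. A stability hypothesis on $F_L$ is necessary, and stability of the initial datum is not enough:

\begin{theorem}\label{thm:sharp}
{\rm (a)} Let $F_0$ be admissible and stable. Suppose that along a sequence $k_0\to\infty$ there are positive solutions $F\in C^1([0,T];\mathcal S)$ of \eqref{BL} with datum $F_0$, whose diffusion matrix $\int{\bf B}F_*dv_*$ is locally integrable on $[0,T]\times\R^3$. If $F(T)\to F_L(T)$ weakly in $L^1$, then $F_L(T)$ has no growing mode.

{\rm (b)} There are a stable admissible $F_0$ and a time $T$ such that $F_L(T)$ has a growing mode.
\end{theorem}

We do not treat the borderline case in which $F_L$ loses stability without acquiring a growing mode. Nor do we treat non-Maxwellian tails.

The key idea comes from \cite{S}. There the integral over $|k|$ in ${\bf B}$ is computed in closed form at $F=\mu$, and its exponential growth is found to cancel the Gaussian in the collision frequency. We show in Section \ref{sec:kernel} that this cancellation holds for every stable admissible $F$. Moreover the leading term that survives depends on $F$ only through its mass. Physically this term is the classical emission of plasma waves by fast particles. It makes \eqref{BL} a regular perturbation of \eqref{Landau} in $X^N$ on bounded time intervals.

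The perturbation is not uniform in time. The radial diffusion coefficient is of size
$$
\Big(1+\frac{\log|v|}{\log k_0}\Big)|v|^{-3},
$$
so the correction dominates at large speeds, and these matter for large times. In Section \ref{sec:energy} we therefore keep the correction in the principal part of the energy estimate. In Section \ref{sec:limit} we prove Theorems \ref{thm:finite} and \ref{thm:global}. We use the splitting between velocity and time of \cite{Ca,SG}, and we allow the high norm to grow slowly. Theorem \ref{thm:sharp} is proved in Section \ref{sec:sharp}. We begin by rewriting the equation.

\section{The Radon Transform and the Dispersion Function, $\Psi$}\label{sec:radon}

In this section we express \eqref{BL} through the Radon transform, a device also used in \cite{DW}, and we collect the linear estimates needed later. Define
$$
Rf(\omega,s)=\int_{\omega^\perp}f(s\omega+y)\,dy,\qquad R^*h(v)=\int_{S^2}h(\omega,\omega\cdot v)\,d\omega .
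$$
Then $m(s)=R\mu=(2\pi)^{-1/2}e^{-s^2/2}$. The operator $Ef=m^{-1}R[\mu f]$ is a Gaussian average over the plane $\omega\cdot v=s$. A prime denotes $\partial_s$, and $\pp=\omega\cdot\nabla$. Inside an integral over $\omega$ with $v$ fixed, $s$ always means $\omega\cdot v$. We have
$$
(Ef)'=E\pp f,\qquad \nabla R^*h=R^*[\omega h'].
$$
The fields $\Omega$ act on functions of $(\omega,s)$ by rotating $\omega$. They commute with $R$, $E$ and $R^*$.

In polar coordinates,
\begin{equation}\label{J}
{\bf B}=\int_{S^2}J(\Psi)\,\omega\otimes\omega\,\delta(\omega\cdot[v-v_*])\,d\omega,
\qquad
J(z)=\frac12\int_0^{k_0^2}\frac{\tau\,d\tau}{|\tau+z|^2}.
\end{equation}
The same formula with $J=1$ gives ${\bf b}$. Put
$$
\gamma=\frac1{\log k_0},\qquad j=J-\log k_0,\qquad U=Eu .
$$
Since $RF=mU$, equation \eqref{BL} becomes
\begin{equation}\label{ueq}
\partial_tu=\int_{S^2}(\pp-s)\left\{D\pp u-Vu\right\}d\omega,
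\quad
D=mU\{1+\gamma j(\Psi)\},\quad V=D\frac{U'}U .
\end{equation}
The Landau equation is the case $\gamma=0$. The integral of $\mu\{D\pp u-Vu\}$ over each plane $\omega\cdot v=s$ is zero, so mass, momentum and energy are conserved. In terms of $g$ we have
\begin{equation}\label{geq}
\begin{gathered}
\partial_tg=\cA g+q(1+g),\qquad q=R^*[sV-V'],\\
\cA f=\int_{S^2}\left\{\pp(D\pp f)-(sD+V)\pp f\right\}d\omega .
\end{gathered}
\end{equation}

Below, $\|\cdot\|$ is the $L^2$ norm on $\R^3$ or on $S^2\times\R$.

\begin{lemma}\label{lem:radon}
We have
\begin{align}
\|\jv^{-p}R^*[h']\|&\le C\|\js^{-p}h\|, && p\ge0,\label{Ra}\\
\|\jv^{-a}R^*h\|&\le C\|\js^{1-a}h\|, && \tfrac12<a\le1,\label{Rb}\\
\|\js^{p+1}Ef\|+\|\js^p(Ef)'\|&\le C\|\jv^pf\|, && p\in\R.\label{Rc}
\end{align}
\end{lemma}

\begin{proof}
Let $\hat h$ be the Fourier transform in $s$. The Fourier transform of $R^*h$ is a constant times
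$$
|\xi|^{-2}\big\{\hat h(\xi/|\xi|,|\xi|)+\hat h(-\xi/|\xi|,-|\xi|)\big\}.
$$
Plancherel's theorem gives $\|R^*[h']\|\le C\|h\|$ and $\||\nabla|^aR^*h\|\le C\||\partial_s|^{a-1}h\|$. Then \eqref{Rb} follows from Hardy's inequality, used with exponent $a<3/2$ in $\R^3$ and, on the Fourier side, with exponent $1-a<1/2$ in $\R$.

The values of $R^*[h']$ on $|v|<\lambda$ depend only on the values of $h$ on $|s|<\lambda$. So the first bound holds between these two sets. Integrating in $\lambda$ gives
$$
\|\rho(|v|)R^*[h']\|\le C\|\rho(|s|)h\|
$$
for every positive nonincreasing $\rho$. This contains \eqref{Ra}. By duality,
\begin{equation}\label{dual}
\|\rho(|s|)^{-1}(R\phi)'\|\le C\|\rho(|v|)^{-1}\phi\| .
\end{equation}

The first half of \eqref{Rc} follows from $|Ef|^2\le E|f|^2$ and, with $r=|v|$,
$$
\int_{S^2}\js^{2p+2}e^{-(r^2-s^2)/2}d\omega=\frac{4\pi}r\int_0^r\js^{2p+2}e^{-(r^2-s^2)/2}ds\le C\jv^{2p}.
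$$
For the second half write $(Ef)'=m^{-1}(R[\mu f])'+sEf$. Then use \eqref{dual} with $\phi=\mu f$ and with $\rho^{-1}$ comparable to $\js^pe^{s^2/2}$.
\end{proof}

We will use the norms
$$
[h]_{N,p}^2=\sum_{i+l\le N}\|\js^p\partial_s^i\Omega^lh\|^2,
\qquad
\|f\|_{N,\infty}=\sum_{i+l\le N}\sup|\nabla^i\Omega^lf| .
$$
The second is also used for functions of $(\omega,s)$, with $\partial_s$ in place of $\nabla$. We have $\|h\|_{N,\infty}\le C[h]_{N+2,0}$. Sobolev's inequality on spheres and on rays gives, as in \cite{K},
\begin{equation}\label{sob}
\jv^{1-a}|f(v)|\le C\sum_{i+l\le3}\|\jv^{-a}\nabla^i\Omega^lf\| .
\end{equation}
Hence $\jv^{1/4}|\nabla^i\Omega^lf|\le C\|f\|_{i+l+3}$. In particular an admissible $u$ tends to one at infinity and has a positive lower bound. Writing $N/2$ for its integer part, we also have
\begin{equation}\label{prod}
\|f_1f_2\|_N\le C\big(\|f_1\|_N\|f_2\|_{N/2,\infty}+\|f_1\|_{N/2,\infty}\|f_2\|_N\big).
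\end{equation}
Finally set
$$
Y_p=[Eg]_{N,-p}+[(Eg)']_{N,-p}.
$$
By \eqref{Rc}, $Y_p\le C\|g\|_N$ for $p\ge3/4$.

We turn to the dispersion function. Let $n=\int F\,dv$, and define $P$ by
\begin{equation}\label{P}
-s^2\Psi(\omega,s)=n+\frac{P(\omega,s)}s .
\end{equation}
The vector $\y=(U,U',\Psi,P,n)$ is an affine function of $g$. Its value at $g=0$ is denoted by $\y_\mu(s)$.

\begin{lemma}\label{lem:y}
All derivatives of $\y_\mu$ are bounded. Further, $\im\Psi=\pi m(U'-sU)$ and
$$
\|\y-\y_\mu\|_{N,\infty}\le C\|g\|_{N+2,\infty},\qquad[\y-\y_\mu]_{N,-p}\le CY_p\quad(p\ge1).
$$
\end{lemma}

\begin{proof}
Let $\mathcal Ch(s)=\lim_{\eta\downarrow0}\int h(r)(s-r-i\eta)^{-1}dr$. This operator is bounded on $L^2(\R)$ and commutes with $\partial_s$ and $\Omega$. It satisfies $s\,\mathcal Ch=\mathcal C[rh]+\int h$.

Take $h=(mU)'=m(U'-sU)$. Then $\Psi=\mathcal Ch$, and the Plemelj formula gives $\im\Psi$. Since $\int h=0$ and $\int rh=-n$,
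$$
P=-\mathcal C[r^3h]-\int r^2h\,dr .
$$
The Gaussian factor in $h$ absorbs every polynomial weight. The bounds now follow from the $L^2$ estimate for $\mathcal C$, together with $H^1(\R)\subset L^\infty(\R)$ for the supremum norms.
\end{proof}

\section{The Collision Kernel, $J(\Psi)$}\label{sec:kernel}

The aim of this section is to show that $D$ and $V$ are well behaved, although $J(\Psi)$ is exponentially large in $s$. As in \cite[Section 3]{S}, we evaluate the integral in \eqref{J}. Since $\tau|\tau+z|^{-2}=\im\{z/(\tau+z)\}/\im z$, we have for $z\notin(-\infty,0]$
$$
j(z)=j_0(z)+j_1(z/k_0^2),
$$
where
$$
j_0(z)=-\frac{\im(z\log z)}{2\im z}=-\frac12\big(\log|z|+\arg z\cot\arg z\big),
\qquad
j_1(\zeta)=\frac{\im(\zeta\log(1+\zeta))}{2\im\zeta}.
$$
The function $j_0$ is smooth off $(-\infty,0]$. The function $j_1$ is smooth in the unit disc and vanishes at zero. Moreover
\begin{equation}\label{j0}
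j_0(z)=\frac\pi2\frac{|\re z|}{|\im z|}+j_0(-z)\quad(\re z<0),
\qquad
j_0(\lambda z)=j_0(z)-\frac12\log\lambda\quad(\lambda>0).
\end{equation}
We write
$$
D=mU+\gamma D^1,\qquad V=mU'+\gamma V^1,\qquad D^1=mUj(\Psi),\qquad V^1=D^1U'/U .
$$

\begin{lemma}\label{lem:kernel}
Let $g_\circ$ be admissible and stable. There are $\rho,\gamma_0,c>0$ such that the following holds for $0<\gamma\le\gamma_0$. Every $g$ in
$$
\cU(g_\circ)=\{g\in X^\infty:\|g-g_\circ\|_{2,\infty}<\rho\}
$$
is stable and satisfies $u\ge c$. On this set
\begin{equation}\label{structure}
D^1=\frac n2\js^{-3}+\js^{-4}\Phi(s,\y).
\end{equation}
Here $\Phi$ is a smooth function which is bounded, with each of its derivatives, uniformly in $\gamma$. Moreover $1+\gamma j(\Psi)\ge1/2$ and $D\ge c(m+\gamma\js^{-3})$.
\end{lemma}

\begin{proof}
For small $\rho$, the functions $u$ and $U$ and the mass $n$ are bounded below on $\cU(g_\circ)$, and $\y$ is bounded by Lemma \ref{lem:y}. Take $\gamma_0$ so small that $|\Psi|\le k_0^2/2$. Choose $s_0\ge1$ such that
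$$
|U'/(sU)|\le1/2,\qquad|P/s|\le n/2\qquad\text{for }|s|\ge s_0 .
$$
In this region $\im\Psi\ne0$, and $Z=n+P/s$ has $\re Z\ge n/2$. By \eqref{P}, \eqref{j0} and the formula for $\im\Psi$,
\begin{equation}\label{tail}
D^1=\frac{\re Z}{2|s|^3\left(1-\frac{U'}{sU}\right)}+mU\big\{\log|s|+j_0(Z)+j_1(\Psi/k_0^2)\big\}.
\end{equation}
The Gaussian has cancelled from the first term. That term equals
$$
\frac n{2|s|^3}+\frac{\re P+nU'/U}{2s|s|^3\left(1-\frac{U'}{sU}\right)} .
$$
So \eqref{structure} holds for $|s|\ge s_0$. After increasing $s_0$, we also have $D^1\ge c|s|^{-3}$ there.

For $|s|\le2s_0$, the values of $\Psi$ at $g_\circ$ form a compact subset of $\mathbb C\setminus(-\infty,0]$. After decreasing $\rho$, the values for all $g\in\cU(g_\circ)$ lie in a slightly larger compact subset. On a neighborhood of it $j$ is smooth, uniformly in $k_0$. We join the two expressions by a partition of unity in $s$, and extend $\Phi$ by a cut-off in $\y$. Finally $j(\Psi)\ge-C$ everywhere, which gives the last two claims for small $\gamma_0$.
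\end{proof}

When $\gamma=0$ we have $D=mU$ and $V=mU'$, and stability plays no role. In that case we also allow unstable $g_\circ$, and $\cU(g_\circ)$ is any ball as above on which $u\ge c$.

We will often use the following consequence of the chain rule. If $\Phi_1$ is smooth and bounded with all its derivatives, and $p\ge1$, then
\begin{equation}\label{chain}
[\Phi_1(s,\y)-\Phi_1(s,\y_\mu)]_{N,-p}\le CY_p .
\end{equation}
The constant depends on $g$ only through $\|g\|_{N/2+2,\infty}$. Indeed, each term in a derivative of the left side is bounded by a product with at least one factor $\y-\y_\mu$ or a derivative of it. At most one such factor has order above $N/2$. Put the factor of highest order in $L^2$ and the others in $L^\infty$, and use Lemma \ref{lem:y}.

For $N\ge12$ we have $\|g\|_{N/2+2,\infty}\le C\|g\|_{N-1}$. So \eqref{structure}, \eqref{chain} and the same argument for differences give the following. We set
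$$
D_*=\js^{-4}+\gamma\js^{-3}.
$$

\noindent{\bf Corollary \ref{lem:kernel}.1}. {\it Let $N\ge12$ and $g\in\cU(g_\circ)$. Uniformly in $\gamma$,
$$
[mU]_{N,1}+[mU']_{N,5/4}+[D^1]_{N,1}+[V^1]_{N,5/4}\le C(1+\|g\|_N),
$$
where $C$ depends on $\|g\|_{N-1}$. In these norms the four functions are Lipschitz in $g$ on bounded subsets of $X^N$. Also $|D'|+|\Omega D|\le CD_*$, where $C$ depends on $\|g\|_{3,\infty}$.}

\section{The Energy Estimate and the Landau Flow}\label{sec:energy}

We now prove one energy estimate for $\cA$ which serves for both short and long times. We then deduce local existence, and the bounds on $F_L$ that we need.

Let $D_0(s)$ be the value of $D$ at $g=0$. The Maxwellian is stable, since for it $\im\Psi=-\pi sm$ and $\Psi(\omega,0)=1$. So Lemma \ref{lem:kernel} shows that for small $\gamma$ the even function $D_0$ satisfies
\begin{equation}\label{D0}
c\,m\le D_0\le C(m+\gamma\js^{-3}),\qquad|\partial_s^iD_0|+|\partial_s^i(sD_0)|\le C_iD_*\quad(i\ge1).
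\end{equation}
For an even function $h(s)$, and with $r=|v|$, the matrix $R^*[h\,\omega\otimes\omega]$ has the eigenvalues
\begin{equation}\label{eig}
\frac{2\pi}{r^3}\int_{-r}^rs^2h\,ds,\qquad\frac\pi r\int_{-r}^r\Big(1-\frac{s^2}{r^2}\Big)h\,ds,
\end{equation}
along $v$ and on $v^\perp$ respectively. Therefore $h=\js^{-4}$ and $h=m$ give comparable quadratic forms, both bounded below by $c\jv^{-3}I$. The dissipation will be measured by
$$
|f|_{\sigma,N}^2=\sum_{i+l\le N}\cE_{i,l},\qquad\cE_{i,l}=\iint w^2D_*\,|\pp\nabla^i\Omega^lf|^2\,d\omega\,dv .
$$
In particular
\begin{equation}\label{diss}
\cE_{i,l}\ge c\|\jv^{-9/4}\nabla^{i+1}\Omega^lf\|^2 .
\end{equation}

\begin{lemma}\label{lem:energy}
Let $N\ge12$, $M\ge1$, and let $\gamma\ge0$ be below an absolute constant. Let $D,V$ be smooth functions on $S^2\times\R$ with
$$
D\ge M^{-1}(m+\gamma\js^{-3}),\qquad|D'|+|\Omega D|\le MD_* ,
$$
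and put $\Theta_N=[D-D_0]_{N,1}+[V]_{N,0}$. There is an inner product $\langle\cdot,\cdot\rangle_N$ on $X^N$, equivalent to the original one, such that for $f\in X^\infty$
$$
\langle\cA f,f\rangle_N\le-c|f|_{\sigma,N}^2+C\|f\|_{L^2(B_{R_0})}^2+C\big(\Theta_{N-1}\|f\|_N+\Theta_N\|f\|_{N-1}\big)\|f\|_N .
$$
The inner product and the constants $c,C,R_0$ depend only on $N$ and $M$.
\end{lemma}

\begin{proof}
Let $\phi=\nabla^i\Omega^lf$ with $i+l\le N$. We estimate $\int w^2\phi\cdot\nabla^i\Omega^l\cA f\,dv$.

We start with the term in which all derivatives fall on $f$. With $A=R^*[D\,\omega\otimes\omega]$, integration by parts gives
\begin{multline*}
\int w^2\phi\cdot\cA\phi\,dv=-\iint w^2D|\pp\phi|^2d\omega\,dv\\
+\frac12\int|\phi|^2\,\nabla\cdot\big\{A\nabla w^2+w^2R^*[(sD+V)\omega]\big\}\,dv .
\end{multline*}
By \eqref{eig} the first term is at most $-c\cE_{i,l}$. In the second term, $D-D_0$ and $V$ contribute at most $C\Theta_3\|f\|_N^2$. By \eqref{eig} again, the contribution of $D_0$ to the divergence is $r^{-2}\partial_r(\lambda\psi)$, where
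$$
\lambda(r)=4\pi\int_0^rs^2D_0\,ds,\qquad\psi=w^2\Big(1-\frac32\jv^{-2}\Big).
$$
For large $r$ we have $\partial_r\psi\le-\psi/r$, $\lambda\ge c$ and $r\partial_r\lambda\le C(r^3m(r)+\gamma)$. So this contribution is negative outside a fixed ball $B_{R_0}$ when $\gamma$ is small. Inside the ball it is bounded, and produces at most $C\|f\|_{H^N(B_{R_0})}^2$.

Next, by rotation invariance and Leibniz' rule, $\nabla^i\Omega^l\cA f-\cA\phi$ is a sum of terms
\begin{equation}\label{comm}
\int_{S^2}\omega^{\otimes i'}\otimes\big\{\pp(h_1\pp f_1)-h_2\pp f_1\big\}\,d\omega,\qquad i'+l'\ge1,
\end{equation}
where
$$
h_1=\partial_s^{i'}\Omega^{l'}D,\qquad h_2=\partial_s^{i'}\Omega^{l'}(sD+V),\qquad f_1=\nabla^{i-i'}\Omega^{l-l'}f .
$$
We split $(D,V)=(D_0,0)+(D-D_0,V)$.

For the first part only $l'=0$ occurs, and $|h_1|+|h_2|\le CD_*$ by \eqref{D0}. Contracting $\omega^{\otimes i'}$ with $\phi$ gives $\pp^{i'}f_1$, which is bounded by $|\pp\nabla^{i-1}\Omega^lf|$. We integrate the outer $\pp$ in \eqref{comm} by parts and use $|\nabla w^2|\le Cw^2$. The result is at most
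$$
C\cE_{i-i',l}^{1/2}\big(\cE_{i,l}^{1/2}+\cE_{i-1,l}^{1/2}\big)\le\frac c2\cE_{i,l}+C\sum_{i''<i}\cE_{i'',l},
$$
where we may make the coefficient of $\cE_{i,l}$ as small as we wish.

For the second part we expand $\pp(h_1\pp f_1)=h_1\pp^2f_1+h_1'\pp f_1$. Only the terms $h_1\pp^2f_1$ with $i'+l'=1$ can contain $N+1$ derivatives of $f$. For them $|h_1|\le CD_*$ and $|h_1|\le C\Theta_3$, so that
$$
\iint w^2|h_1||\pp^2f_1||\phi|\,d\omega\,dv\le C\Theta_3^{1/2}|f|_{\sigma,N}\|f\|_N .
$$
Every other term is a derivative of $f$ of order at most $N$ times a coefficient. The coefficient is $R^*$ applied to $h_1$, $h_1'$ or $h_2$, multiplied by a monomial in $\omega$. If $i'+l'\le N-4$, it is bounded by $C\Theta_{N-1}$. Otherwise \eqref{Ra} and \eqref{Rb} bound it in $L^2(\jv^{-2}dv)$ by $C\Theta_N$. In that case the derivative of $f$ has order at most $5$, so by \eqref{sob} it is at most $C\jv^{-1/4}\|f\|_8$. Since $w=\jv^{-1}\jv^{1/4}$, in both cases the product has $X^0$ norm at most
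$$
C(\Theta_{N-1}\|f\|_N+\Theta_N\|f\|_{N-1}).
$$

Now define $\langle f,f\rangle_N=\sum_{i+l\le N}\kappa^i\|w\nabla^i\Omega^lf\|^2$. For small $\kappa$, the terms $\cE_{i'',l}$ with $i''<i$ are absorbed. By \eqref{diss} and interpolation,
$$
\|f\|_{H^N(B_{R_0})}^2\le\eta|f|_{\sigma,N}^2+C_\eta\|f\|_{L^2(B_{R_0})}^2
$$
for every $\eta>0$. Young's inequality completes the proof.
\end{proof}

The same product estimates and Lemma \ref{lem:radon} show that, for $N\ge12$,
\begin{equation}\label{upper}
\|\cA f\|_N\le C\big([D]_{N,1}+[V]_{N,0}\big)\|f\|_{N+2},\qquad\|q\|_N\le C[V]_{N,5/4}.
\end{equation}

\begin{lemma}\label{lem:local}
Let $g_0\in\cU(g_\circ)$ and $0\le\gamma\le\gamma_0$. Then \eqref{geq} has a unique smooth solution with datum $g_0$ for a short time. It can be continued as long as $\|g\|_{12}$ stays bounded and $g$ stays away from the boundary of $\cU(g_\circ)$. On bounded intervals of this kind all norms $\|g\|_N$ are bounded, uniformly in $\gamma$.
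\end{lemma}

\begin{proof}
Given a continuous curve $\bar g(t)$ in $\cU(g_\circ)$, let $\bar\cA$ and $\bar q$ be its coefficients, and consider
$$
\partial_tg=\bar\cA g+\bar q(1+g),\qquad g(0)=g_0 .
$$
This is a linear equation whose coefficients are bounded with all their $\nabla$ and $\Omega$ derivatives. It is solved in $X^\infty$ by adding a vanishing viscosity $\eta\Delta$, which commutes with $\nabla$ and $\Omega$, and using Lemma \ref{lem:energy}. By that lemma, Corollary \ref{lem:kernel}.1, \eqref{prod} and \eqref{upper},
\begin{equation}\label{tame}
\frac d{dt}\langle g,g\rangle_N\le C\big(1+\|\bar g\|_N^2+\|g\|_N^2\big),\qquad N\ge12 .
\end{equation}
Here $C$ depends on $\|\bar g\|_{N-1}$ and $\|g\|_{N-1}$. The inner product depends only on $N$, on $\cU(g_\circ)$ and on a bound for $\|\bar g\|_{12}$.

We iterate the map $\bar g\mapsto g$, starting from $g_0$. On a short interval \eqref{tame} keeps the iterates bounded in $X^{14}$. Then \eqref{upper} keeps them close to $g_0$ in $X^{12}$, and hence in $\cU(g_\circ)$. By induction on $N$, \eqref{tame} bounds them in every $X^N$ on the same interval.

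The difference $f$ of the solutions corresponding to $\bar g_1$ and $\bar g_2$ satisfies
$$
\frac d{dt}\langle f,f\rangle_{12}\le C\|f\|_{12}\big(\|f\|_{12}+\|\bar g_1-\bar g_2\|_{12}\big).
$$
This follows from \eqref{upper}, the $X^{14}$ bound, and the Lipschitz property in Corollary \ref{lem:kernel}.1. It gives convergence of the iteration, and uniqueness. The last two statements follow from \eqref{tame} with $\bar g=g$, by induction on $N$.
\end{proof}

For the Landau equation we use three published facts about smooth, positive, rapidly decreasing solutions.
\begin{itemize}
\item The Fisher information $\int|\nabla F|^2/F\,dv$ is nonincreasing \cite{GS}.
\item Every polynomial moment grows at most linearly in time. If a global solution is normalized and has a stretched exponential moment initially, then $\|F(t)-\mu\|_{L^1}\le Ce^{-t^c}$ for some $c>0$ \cite{CDH}.
\item ${\bf b}*F\ge c\jv^{-3}I$, with $c$ depending only on the mass and on bounds for the energy and entropy; see \cite{Si}.
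\end{itemize}
From now on $\theta(t)$ denotes any function bounded by $C_p(1+t)^{-p}$ for every $p$.

\begin{lemma}\label{lem:landau}
For admissible $F_0$, the smooth solution $F_L$ of \eqref{Landau} is global. If $F_0$ is normalized, then $u_L=1+g_L$ is bounded above and below by positive constants, and $\sup_{t\ge0}\|g_L(t)\|_N<\infty$ for every $N$.
\end{lemma}

\begin{proof}
Let $\mathfrak p$ denote any function bounded by $C(1+t)^C$, and write $F=F_L$. The Fisher information bounds $\|F\|_{L^3}$. With the moment bounds, this gives $\|\jv^pF\|\le\mathfrak p$ for every $p$, as long as the solution exists.

Fix $N\ge1$ and put $\mathsf D=\|\jv^{-3/2}\nabla^{N+1}F\|$. The Gagliardo-Nirenberg inequality on unit cubes gives, for $i\le N$ and every $p$,
\begin{equation}\label{GN}
\|\jv^p\nabla^iF\|\le\mathfrak p\,(1+\mathsf D)^{\frac i{N+1}},\qquad
\|\jv^p\nabla^iF\|_{L^3}\le\mathfrak p\,(1+\mathsf D)^{\frac{i+1/2}{N+1}} .
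\end{equation}
With $A={\bf b}*F$, the equation is $\partial_tF=\nabla\cdot(A\nabla F-F\,\nabla\cdot A)$. We also have $\|\nabla^{i+1}A\|_{L^6}\le C\|\nabla^iF\|$. Therefore
\begin{align*}
\frac d{dt}\|\nabla^NF\|^2+c\,\mathsf D^2&\le C\,\mathsf D\sum_{i=0}^N\|\nabla^{i+1}A\|_{L^6}\|\jv^{3/2}\nabla^{N-i}F\|_{L^3}\\
&\le\mathfrak p\,(1+\mathsf D)^{1+\frac{N+1/2}{N+1}} .
\end{align*}
The exponent is less than two, so $\|\nabla^NF\|\le\mathfrak p$. By interpolation, every Schwartz seminorm of $F$ is bounded by some $\mathfrak p$.

For $\gamma=0$ we have $D-D_0=R[F-\mu]$ and $V=(\partial_s+s)R[F-\mu]$. So $\Theta_N$ and $\|q\|_N$ are bounded by Schwartz seminorms of $F-\mu$, and $\js^4(|D'|+|\Omega D|)$ by those of $F$. The maximum principle for \eqref{geq} gives
$$
e^{-\int_0^t\|q\|_{L^\infty}}\inf u(0)\le u(t)\le e^{\int_0^t\|q\|_{L^\infty}}\sup u(0).
$$
On any bounded interval Lemma \ref{lem:energy} now applies, and yields
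\begin{equation}\label{Lgron}
\frac d{dt}\langle g_L,g_L\rangle_N\le C\|F-\mu\|^2+C\big(\Theta_N+\|q\|_N\big)\big(1+\|g_L\|_N^2\big).
\end{equation}
So the solution is global.

If $F_0$ is normalized, we interpolate between the decay in $L^1$ and the polynomial bounds. Every Schwartz seminorm of $F-\mu$ is then at most $\theta(t)$. Thus the bounds on $u$, and the constant $M$ in Lemma \ref{lem:energy}, are uniform in time, and the coefficients in \eqref{Lgron} are integrable.
\end{proof}

\section{Convergence, Global Existence and Decay}\label{sec:limit}

In this section we prove the first two theorems. We begin with bounded intervals, where we also allow the two initial data to differ.
\medskip

\noindent{\it Proof of Theorem \ref{thm:finite}.}
The curve $g_L([0,T])$ is compact in $X^{12}$, so finitely many of the sets $\cU$ cover it. There is $\rho_1>0$ such that each ball $\|g-g_L(t)\|_{12}\le\rho_1$ lies well inside one of them.

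Let $g$ solve \eqref{geq}, and put $f=g-g_L$. With $\cA_L,q_L$ denoting the coefficients of the Landau solution,
$$
\partial_tf=\cA f+qf+(\cA-\cA_L)g_L+(q-q_L)(1+g_L).
$$
The differences of the coefficients are
$$
D-D_L=mEf+\gamma D^1,\qquad V-V_L=m(Ef)'+\gamma V^1 .
$$
As long as $\|f\|_{12}\le\rho_1$, Lemma \ref{lem:energy}, Corollary \ref{lem:kernel}.1 and \eqref{upper} give
$$
\frac d{dt}\langle f,f\rangle_{12}\le C\|f\|_{12}(\|f\|_{12}+\gamma).
$$
Hence
\begin{equation}\label{compare}
\|f(t)\|_{12}\le C\big(\|f(0)\|_{12}+\gamma t\big).
\end{equation}
If $\|f(0)\|_{12}+\gamma$ is small, the condition $\|f\|_{12}\le\rho_1$ is never violated. By Lemma \ref{lem:local} the solution exists on $[0,T]$, and all its norms are bounded uniformly in $\gamma$. When $f(0)=0$, the same estimate in $X^N$ then gives $\|f(t)\|_N\le C_N\gamma t$. \qed
\medskip

For $\gamma=0$ this proof needs no stability. So \eqref{compare} also shows that the Landau flow is continuous in $X^{12}$.
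\medskip

\noindent{\bf Remark \ref{thm:finite}.1}. The rate is optimal. Let $F_0$ be isotropic, and put $\kappa_0=\Psi(\omega,0)$. We will see in the proof of Corollary \ref{thm:global}.1 that $\kappa_0>0$ and that $F_L$ is always stable. At $t=0$ and $v=0$ the bracket in \eqref{ueq} vanishes, so
$$
\partial_tf(0,0)=\gamma\,j(\kappa_0)\,\partial_tg_L(0,0),\qquad j(\kappa_0)\to-\tfrac12(1+\log\kappa_0)\quad\text{as }k_0\to\infty .
$$
The bound $\|f\|_{14}\le C\gamma t$ and the Lipschitz property of $D^1,V^1$ give
$$
|\partial_tf(t,0)-\partial_tf(0,0)|\le C\gamma t .
$$
Suppose that $\kappa_0\ne1/e$ and $\partial_tg_L(0,0)\ne0$. Both conditions hold for suitable small normalized perturbations of $\mu$, since $\kappa_0=1$ at $\mu$ and $\Delta g_0(0)$ can be varied freely. Then $|f(t,0)|\ge c\gamma$ at a small fixed time. Since $\|f\|_{12}\le C\gamma$, interpolation on the unit ball gives $|f(t)|_\mu\ge c\gamma$.
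\medskip

For large times we first establish decay with a Gaussian weight. Let ${\bf P}$ be the orthogonal projection in $L^2(\mu\,dv)$ onto the span of $1,v,|v|^2$, and put $h^\perp=h-{\bf P}h$. We use Guo's coercivity estimate for the linearized Landau operator \cite{G}:
\begin{equation}\label{guo}
\begin{split}
\mathcal I(h)&\equiv\frac12\iint\mu\mu_*\,(\nabla h-\nabla h_*)\cdot{\bf b}(v-v_*)(\nabla h-\nabla h_*)\,dv\,dv_*\\
&\ge c\int\mu\jv^{-1}|h^\perp|^2dv+c\iint\mu m|\pp h^\perp|^2d\omega\,dv .
\end{split}
\end{equation}

\begin{lemma}\label{lem:decay}
Let $F$ be a smooth normalized solution of \eqref{ueq} on $[0,T]$, with $M^{-1}\le u\le M$ and $1+\gamma j(\Psi)\ge1/2$. Then $|g(t)|_\mu\le Ce^{-c_0t^{2/3}}$ on $[0,T]$, where $C$ and $c_0>0$ depend only on $M$.
\end{lemma}

\begin{proof}
Put $h=\log u$ and $H=\int\mu(u\log u-u+1)\,dv$. Then $H$, $|g|_\mu^2$ and $\int\mu gh\,dv$ are comparable. By \eqref{J}, $\gamma{\bf B}\ge{\bf b}/2$. So the $H$-theorem gives
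$$
-\frac{dH}{dt}=\frac\gamma2\iint FF_*(\nabla h-\nabla h_*)\cdot{\bf B}(\nabla h-\nabla h_*)\,dv\,dv_*\ge\frac{\mathcal I(h)}{2M^2}.
$$
By the conservation laws, $\int\mu gh\,dv=\int\mu gh^\perp dv$. Hence $H\le C|h^\perp|_\mu^2$.

Since $|h^\perp|\le C\jv^2$, splitting at $|v|=\rho\ge1$ and using \eqref{guo} gives
$$
H\le-C\rho\frac{dH}{dt}+Ce^{-\rho^2/4}.
$$
For $t\ge1$ we integrate this over $[0,t]$ with the fixed value $\rho=t^{1/3}$.
\end{proof}

\noindent{\it Proof of Theorem \ref{thm:global}.}
We take $N=12$ and write $|g|_\sigma=|g|_{\sigma,12}$. Choose $\rho_0\le1/2$ so small that the set $\|g\|_{8,\infty}\le\rho_0$ lies well inside $\cU(0)$. On this set Lemma \ref{lem:energy} applies with an absolute constant $M$. With the corresponding inner product, let
$$
\cN^2=1+\langle g,g\rangle_{12}.
$$
By Lemma \ref{lem:landau} there is $M_1\ge2$ such that the Landau solution satisfies $2/M_1\le u_L\le M_1/2$ and $\cN\le M_1/2$ for all time.

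Let $t_1$ be a large time, to be fixed below. By \eqref{compare}, if $\gamma$ is small depending on $t_1$, then $g$ exists on $[0,t_1]$ and satisfies $1/M_1\le u\le M_1$ and $\cN\le M_1$ there. We claim that for all $t\ge t_1$
\begin{equation}\label{boot}
\|g(t)\|_{8,\infty}\le\rho_0,\qquad\cN(t)\le2M_1(t/t_1)^{1/24}.
\end{equation}
We assume this on an interval $[t_1,t_2]$ and improve it. In Steps 1 to 3, the constants and the functions $\theta$ may depend on $M_1$, but not on $t_1$, $t_2$ or $\gamma$.
\smallskip

{\it Step 1. The perturbation is negligible at low speeds.}
Lemma \ref{lem:decay} applies on $[0,t_2]$. Put
$$
S=(c_0/2)^{1/2}t^{1/3},
$$
which is at least one if $t_1$ is large. Since $\mu^{-1/2}\le Ce^{S^2}$ on $B_{2S}$, we have $\|g\|_{L^2(B_{2S})}\le Ce^{-c_0t^{2/3}/2}$. We interpolate this with \eqref{boot} and with \eqref{diss}, which controls $\nabla^{13}g$. The weights cost only powers of $S$, so
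\begin{equation}\label{inner}
\|g\|_{H^{11}(B_{2S})}\le\theta(t),\qquad\|g\|_{H^{12}(B_{2S})}\le\theta(t)(1+|g|_\sigma).
\end{equation}
Using the first bound inside $B_S$ and \eqref{sob} outside, we obtain
\begin{equation}\label{sup}
\|g(t)\|_{8,\infty}\le Ct^{-1/12}(t/t_1)^{1/24}.
\end{equation}
This used only the bounds on $u$ and on $\cN$, so it holds in particular at $t=t_1$. For large $t_1$ it gives the first half of \eqref{boot} with $\rho_0/2$.

Next we show that
\begin{equation}\label{Yp}
Y_p\le C_pS^{-p-1/4}\cM\quad(p\ge5/4),\qquad\text{where }\cM=\cN+S^{3/2}|g|_\sigma .
\end{equation}
Let $\chi$ be a radial cut-off which equals one on $B_S$ and is supported in $B_{2S}$. By \eqref{inner}, $\|\chi g\|_{12}\le\theta(1+|g|_\sigma)$. So $\chi g$ contributes at most $\theta\cM$ to $Y_p$.

For $g_1=(1-\chi)g$ we use only the first half of \eqref{Rc}, together with $(Eg_1)'=E\pp g_1$. Terms in which $\chi$ is differentiated are again controlled by \eqref{inner}. With \eqref{diss} we get
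\begin{align*}
[Eg_1]_{12,-p}&\le C\sum_{i+l\le12}\|\jv^{-p-1}\nabla^i\Omega^lg_1\|\le CS^{-p-1/4}\cN+\theta\cM,\\
[(Eg_1)']_{12,-p}&\le C\sum_{i+l\le12}\|\jv^{-p-1}\nabla^{i+1}\Omega^lg_1\|\le CS^{-p+5/4}|g|_\sigma+\theta\cM .
\end{align*}
This proves \eqref{Yp}.
\smallskip

{\it Step 2. The coefficients.}
The mass is $n=1$. So the leading term of \eqref{structure} cancels from $D-D_0$, and
$$
D-D_0=mEg+\gamma\js^{-4}\{\Phi(s,\y)-\Phi(s,\y_\mu)\}.
$$
The function $V^1$ is $\js^{-3}$ times a smooth function of $(s,\y)$ which vanishes at $\y_\mu$. Thus \eqref{chain} and \eqref{Yp} give
\begin{equation}\label{Theta}
\Theta_{12}\le CY_3\le CS^{-13/4}\cM .
\end{equation}

For $q$ the bound \eqref{upper} is too weak. We gain one power of $s$ from the fact that, by \eqref{structure}, the leading part of $V^1$ is $\frac12\js^{-3}(\log U)'$. We can therefore write $sV-V'=h_1'+h_2$, with
\begin{align*}
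h_1&=\frac\gamma2s\js^{-3}\log U-V,\\
h_2&=smU'+\gamma s\js^{-4}\Phi(s,\y)\frac{U'}U-\frac\gamma2\big(s\js^{-3}\big)'\log U .
\end{align*}
Let $a=3/4$ or $a=1$. By \eqref{Ra}, \eqref{Rb} and \eqref{chain},
$$
\sum_{i+l\le12}\|\jv^{-a}\nabla^i\Omega^lq\|\le C[h_1]_{12,-a}+C[h_2]_{12,1-a}\le C\gamma Y_{2+a}+CY_3 .
$$
The first value of $a$ gives the norm of $X^{12}$. The second gives a supremum bound through \eqref{sob}. Hence
\begin{equation}\label{qbound}
\|q\|_{12}\le C\big(\gamma S^{-3}+S^{-13/4}\big)\cM,\qquad\|q\|_{6,\infty}\le CS^{-13/4}\cM .
\end{equation}

{\it Step 3. The high norm.}
By Lemma \ref{lem:energy}, \eqref{prod}, \eqref{Theta} and \eqref{qbound},
$$
\frac d{dt}\cN^2+c|g|_\sigma^2\le\theta+C\gamma S^{-3}\cM\cN+CS^{-13/4}\cM\cN^2 .
$$
We insert the definition of $\cM$ and absorb $|g|_\sigma$ by Young's inequality. Since $\cN\ge1$ and $S^3$ is a constant times $t$,
$$
\frac d{dt}\log\cN\le C\big(\gamma t^{-1}+t^{-13/12}\cN+t^{-7/6}\cN^2\big).
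$$
By \eqref{boot}, the integral of the last two terms over $[t_1,t_2]$ is at most $Ct_1^{-1/12}$. Therefore
$$
\cN(t)\le M_1\exp\big(Ct_1^{-1/12}\big)\,(t/t_1)^{C\gamma}\le\tfrac32M_1(t/t_1)^{1/24},
$$
if we choose first $t_1$ large and then $\gamma$ small.

Both halves of \eqref{boot} have been improved. By continuity and Lemma \ref{lem:local}, the solution is global and \eqref{boot} holds for all $t\ge t_1$. The solution is stable because it stays in the sets $\cU$. The two decay estimates are Lemma \ref{lem:decay} and \eqref{sup}. All of this applies to $g_L$ as well, as the case $\gamma=0$.
\smallskip

{\it Step 4. The error.}
Let $f=g-g_L$, so that ${\bf P}f=0$. Put $\mathsf E^2=\iint\mu m|\pp f|^2d\omega\,dv$. Subtracting the two equations \eqref{ueq} gives
\begin{align*}
\frac12\frac d{dt}|f|_\mu^2+\mathcal I(f)=&-\iint\mu m\,\pp f\,\big\{Eg_L\,\pp f-(Ef)'g\big\}\,d\omega\,dv\\
&-\iint\mu m\,\pp f\,\big\{Ef\,\pp g-(Eg_L)'f\big\}\,d\omega\,dv\\
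&-\gamma\iint\mu\,\pp f\,\big\{D^1\pp g-V^1u\big\}\,d\omega\,dv .
\end{align*}
By \eqref{guo}, $\mathcal I(f)\ge c\,\mathsf E^2$. By Jensen's inequality on each plane, the first line on the right is at most $(\|g_L\|_{L^\infty}+\|g\|_{L^\infty})\mathsf E^2$. By \eqref{sup} this is absorbed for $t\ge t_1$, provided $t_1$ was chosen large enough.

From \eqref{inner} and \eqref{sup} we have $\mu^{1/4}(|\nabla g|+|\nabla g_L|)\le\theta(t)$. Hence
$$
m\,E|\nabla g|^2+m\,E|\nabla g_L|^2\le\theta(t),
$$
and the second line is at most $\theta\,\mathsf E|f|_\mu$.

In the third line we use $|D^1|\le C$, $|V^1|\le CE|\nabla g|$ and $|\jv^{-3/2}\nabla f|_\mu\le C\mathsf E$. This bounds it by
$$
C\gamma\,\mathsf E\,|\jv^{3/2}\nabla g|_\mu\le\gamma\,\theta\,\mathsf E .
$$
Altogether
$$
\frac d{dt}|f|_\mu^2\le\theta(t)\big(|f|_\mu^2+\gamma^2\big)\qquad(t\ge t_1).
$$
On $[0,t_1]$ we have $|f|_\mu\le C\gamma$ by \eqref{compare}. Gronwall's inequality finishes the proof. \qed
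\medskip

\noindent{\it Proof of Corollary \ref{thm:global}.1.}
Steps 1 to 3 used the initial datum only through its normalization and through \eqref{compare}. Apply them with $\gamma=0$ to a normalized datum close to $g_L(0)$ in $X^{12}$. Its Landau solution stays in sets $\cU$ centered at stable states, so it is stable for all time. This proves openness.

Isotropy is preserved, by uniqueness. For a positive isotropic $F$ we have $(RF)'=-2\pi sF(|s|)$. So $\im\Psi\ne0$ for $s\ne0$, while $\Psi(\omega,0)=4\pi\int_0^\infty F(r)\,dr>0$. Thus $F$ is stable.

Finally, Lemma \ref{lem:landau}, Lemma \ref{lem:decay} and the argument for \eqref{sup} show that $\|g_L(t)\|_{2,\infty}\to0$ for every admissible normalized datum. So $g_L(t)\in\cU(0)$ for all large $t$. \qed

\section{Growing Modes and the Failure of the Approximation}\label{sec:sharp}

It remains to prove Theorem \ref{thm:sharp}. Part (a) rests on the fact that the integrability of the diffusion matrix prevents zeros of $\epsilon$ from crossing the real axis. For part (b) we use a two-stream distribution which is stabilized by a small cold core. Collisions heat the core, and its shielding is lost.
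\medskip

\noindent{\it Proof of Theorem \ref{thm:sharp}.}
(a) By \eqref{J}, the trace of the diffusion matrix is $R^*[J(\Psi)RF]$. Its integral over $B_\rho$ equals
$$
\pi\iint(\rho^2-s^2)_+\,J(\Psi)\,RF\,ds\,d\omega .
$$
Since $RF$ is positive and continuous, $J(\Psi)$ is locally integrable in $(t,\omega,s)$. By \eqref{J} and Fubini's theorem, for almost every $(\omega,\tau)\in S^2\times(0,k_0^2)$ the function $|\tau+\Psi|^{-2}$ is locally integrable in $(t,s)\in[0,T]\times\R$. But $\Psi$ is Lipschitz in these two variables, so a zero of $\tau+\Psi$ would make this integral diverge. Hence there is no such zero.

The function $\Psi(\omega,\cdot)$ is holomorphic in the lower half-plane, continuous up to the boundary, and vanishes at infinity. By the argument principle, the number of zeros of $\tau+\Psi$ in the half-plane does not depend on $t$. At $t=0$, stability shows in the same way that it does not depend on $\tau>0$, and it is zero for large $\tau$. So at time $T$ there are no zeros for almost every $(\omega,\tau)$. By Hurwitz's theorem there are none for any $(\omega,\tau)\in S^2\times(0,k_0^2)$.

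Finally, \eqref{Psi} can be written as $\Psi(\omega,z)=-\int F(v)(z-\omega\cdot v)^{-2}dv$. Weak convergence in $L^1$ therefore implies locally uniform convergence of $\Psi(\omega,\cdot)$ in the open half-plane. Hurwitz's theorem shows that $F_L(T)$ has no growing mode.

(b) For $0<\ell<1$ and $\lambda>0$, consider the admissible function
$$
F_{\ell,\lambda}=F^\flat+\mu(v/\ell),\qquad F^\flat=\big(1+\lambda v_1^2e^{-|v|^2/2}\big)\mu .
$$
With $\bar\omega=(\omega_2,\omega_3)$, a direct computation gives
\begin{equation}\label{example}
\begin{gathered}
-\frac{(RF_{\ell,\lambda})'}s=m(s)\Big\{1-\lambda e^{-s^2/2}\Big(\omega_1^2(1-s^2)-\frac{|\bar\omega|^2}2\Big)\Big\}+m(s/\ell),\\
\Psi(\omega,0)=1+\ell-\frac\lambda{2\sqrt2}\big(1-2|\bar\omega|^2\big).
\end{gathered}
\end{equation}
Put $\lambda_\ell=2\sqrt2(1+\ell)$. We claim that for small $\ell$ the function $F_{\ell,\lambda}$ is stable whenever $2\sqrt2\le\lambda<\lambda_\ell$.

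By \eqref{example}, $\Psi(\omega,0)>0$ in this range. So if the claim fails along a sequence $\ell\to0$, there are points $(\omega,s)$ with $s\ne0$, $(RF_{\ell,\lambda})'=0$ and $\re\Psi\le0$. The first line of \eqref{example} forces $|s|<1$, so we may assume that these points converge to some $(\omega^0,s^0)$. The core contributes $O(\ell)$ to $\Psi$, uniformly. Hence the dispersion function $\Psi^\flat$ of $F^\flat$, with $\lambda=2\sqrt2$, satisfies $\re\Psi^\flat(\omega^0,s^0)\le0$.

If $s^0=0$, then $\Psi^\flat(\omega^0,0)=2|\bar\omega^0|^2$ forces $\omega^0=\pm e_1$. The right side of the first line of \eqref{example} then has upper limit at most $m(0)(2-2\sqrt2)<0$. This is a contradiction.

If $s^0\ne0$, then $s^0$ is a critical point of the even function $h=RF^\flat(\omega^0,\cdot)$. The function subtracted in the braces of \eqref{example} is strictly decreasing in $s>0$ wherever it is positive. So $s^0$ is a global maximum of $h$, and
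$$
\re\Psi^\flat(\omega^0,s^0)=\int_\R\frac{h(s^0)-h(r)}{(s^0-r)^2}\,dr>0 .
$$
This is again a contradiction, and the claim follows.

Now let $\lambda=\lambda_\ell$ and $F=F_{\ell,\lambda_\ell}$. For functions even in $v_1$, put
$$
\mathcal K[f]=-\int\frac{\partial_1f}{v_1}\,dv .
$$
Then $\mathcal K[F]=\Psi(e_1,0)=0$, and $\mathcal K[f(\cdot/\ell)]=\ell\,\mathcal K[f]$. The right side of \eqref{Landau} is $Q=({\bf b}*F):\nab^2F+8\pi^2F^2$, where $\nab^2F$ is the Hessian matrix of $F$.

The part $({\bf b}*F):\nab^2F^\flat+8\pi^2(F^\flat)^2$ contributes $O(1)$ to $\mathcal K[Q]$ as $\ell\to0$, because ${\bf b}*F$ is bounded in $C^2$. The rest of $Q$ is $\ell^{-2}f_\ell(v/\ell)$, where $f_\ell\to A^0:\nab^2\mu$ in $\mathcal S$. Here $A^0$ is the positive definite matrix $({\bf b}*F^\flat)(0)$ at $\lambda=2\sqrt2$, and
$$
\mathcal K[A^0:\nab^2\mu]=-A^0_{11}\int\frac{m'''(s)}s\,ds=-2A^0_{11}.
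$$
Thus $\mathcal K[Q]=-(2A_{11}^0+o(1))/\ell$. We fix $\ell$ so small that this is negative.

The Landau solution with datum $F_{\ell,\lambda_\ell}$ then has $\Psi(e_1,0)<0$ at some small time $T>0$. By the continuity of the Landau flow, the same is true for the stable datum $F_0=F_{\ell,\lambda}$, if $\lambda<\lambda_\ell$ is close to $\lambda_\ell$. Since $F_L(T)$ is even in $v_1$, the number $\Psi(e_1,-iy)$ is real for $y>0$. It is negative for small $y$, which gives a growing mode. \qed

\providecommand{\nab}{\nabla}

\begin{thebibliography}{CGMT}

\bibitem[AV]{AV} R. Alexandre and C. Villani, \emph{On the Landau approximation in plasma physics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{21} (2004), 61--95.

\bibitem[B]{B} R. Balescu, \emph{Irreversible processes in ionized gases}, Phys. Fluids \textbf{3} (1960), 52--63.

\bibitem[Ca]{Ca} R. E. Caflisch, \emph{The Boltzmann equation with a soft potential. I}, Comm. Math. Phys. \textbf{74} (1980), 71--95.

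\bibitem[CDH]{CDH} K. Carrapatoso, L. Desvillettes and L. He, \emph{Estimates for the large time behavior of the Landau equation in the Coulomb case}, Arch. Ration. Mech. Anal. \textbf{224} (2017), 381--420.

\bibitem[CGMT]{CGMT} J. A. Carrillo, T. S. Gutleb, A. Medaglia and Y. Tang, \emph{A particle method for the space homogeneous Lenard-Balescu equation}, arXiv:2611.30808.

\bibitem[DW]{DW} M. Duerinckx and R. Winter, \emph{Well-posedness of the Lenard-Balescu equation with smooth interactions}, Arch. Ration. Mech. Anal. \textbf{247} (2023); arXiv:2111.13320.

\bibitem[GS]{GS} N. Guillen and L. Silvestre, \emph{The Landau equation does not blow up}, Acta Math. \textbf{234} (2025), 315--375.

\bibitem[G]{G} Y. Guo, \emph{The Landau equation in a periodic box}, Comm. Math. Phys. \textbf{231} (2002), 391--434.

\bibitem[JN]{JN} J. Jung and T. T. Nguyen, \emph{Regular Lenard-Balescu equations in a periodic box}, arXiv:2605.27802.

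\bibitem[K]{K} S. Klainerman, \emph{Uniform decay estimates and the Lorentz invariance of the classical wave equation}, Comm. Pure Appl. Math. \textbf{38} (1985), 321--332.

\bibitem[L]{L} A. Lenard, \emph{On Bogoliubov's kinetic equation for a spatially homogeneous plasma}, Ann. Physics \textbf{10} (1960), 390--400.

\bibitem[ML]{ML} A. H. Merchant and R. L. Liboff, \emph{Spectral properties of the linearized Balescu-Lenard operator}, J. Math. Phys. \textbf{14} (1973), 119--129.

\bibitem[P]{P} O. Penrose, \emph{Electrostatic instabilities of a uniform non-Maxwellian plasma}, Phys. Fluids \textbf{3} (1960), 258--265.

\bibitem[Si]{Si} L. Silvestre, \emph{Upper bounds for parabolic equations and the Landau equation}, J. Differential Equations \textbf{262} (2017), 3034--3055.

\bibitem[S]{S} R. M. Strain, \emph{On the linearized Balescu-Lenard equation}, Comm. Partial Differential Equations \textbf{32} (2007), 1551--1586.

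\bibitem[SG]{SG} R. M. Strain and Y. Guo, \emph{Exponential decay for soft potentials near Maxwellian}, Arch. Ration. Mech. Anal. \textbf{187} (2008), 287--339.

\end{thebibliography}
\end{document}
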